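\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Pp}{{\mathfrak P}}
\newcommand{\gl}{{\mathfrak l}}
\newcommand{\gc}{{\mathfrak c}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\title[Eliminating Irrational Newforms]{Eliminating Irrational Newforms in the Modular Approach to Diophantine Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Frey curves, level-lowering, congruences between modular forms, auxiliary functions, Rankin--Selberg convolutions}
\subjclass[2020]{Primary 11F33, 11D41, Secondary 11F80, 11G05}

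\begin{abstract}
Suppose that the mod $p$ representation of an elliptic curve over $\Q$ arises from a newform of weight $2$ and level $N$. We show that it arises from an elliptic curve of conductor dividing $N$ as soon as
\[
p>C(\eps)\,N^{3/2+\eps}M^{3/4},
\]
where $M$ is the product of the odd primes whose squares divide $N$. The classical bound, due to Kraus, is exponential in $N$. If the curve has few small primes of multiplicative reduction, the exponent $3/2$ drops to $1$. The proof combines an auxiliary function on $X_0(N)$ with Rankin--Selberg theory. We give an application to the equation $Ax^p+By^p+Cz^p=0$.
\end{abstract}
\maketitle

\section{Introduction}

Since the proof of Fermat's Last Theorem, the modular approach has become one of the main tools for exponential Diophantine equations. A solution with prime exponent $p$ gives a Frey curve $E$, about which little is known, and a newform $f$, whose level $N$ is known exactly. If $f$ is rational then it corresponds to an elliptic curve of conductor $N$, and such curves can often be classified. If $f$ is irrational then $p$ is bounded in terms of $N$, by taking a norm from the coefficient field of $f$. The degree of this field may be proportional to $N$, and so the bound is exponential.

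This paper is concerned with the true size of that bound: how large must $p$ be, in terms of $N$ alone, before the irrational newforms can be ignored?

All our newforms have weight $2$ and trivial character. We write $c_n(f)$ for the Fourier coefficients of $f$. We say that $E[p]$ \emph{arises from} $f$ if, after extension of scalars, it is isomorphic to $\overline{\rho}_{f,\Pp}$ for some prime $\Pp\mid p$ of the coefficient field. Throughout, $M$ is the product of the odd primes $l$ with $l^2\mid N$.

\begin{thm}\label{thm:main}
For every $\eps>0$ there is a constant $C(\eps)$ with the following property. Let $E/\Q$ be an elliptic curve and $p$ a prime such that $E[p]$ arises from a newform of level $N$. If
\[
p>C(\eps)\,N^{3/2+\eps}M^{3/4},
\]
then $E[p]\cong F[p]$ for an elliptic curve $F/\Q$ whose conductor divides $N$.
\end{thm}

Nothing is assumed about the height or the conductor of $E$. For the Frey curves of signature $(p,p,p)$ we have $M=1$. Since $M\le\sqrt N$, the bound is $O_\eps(N^{15/8+\eps})$ at every level.

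Theorem~\ref{thm:main} comes from a more precise statement, in which only the local information supplied by $E$ appears.

\begin{thm}\label{thm:local}
Let $0<\eps<1$, let $N$ be sufficiently large in terms of $\eps$, and put $Z=N^{1+\eps/2}\sqrt M$. Let $f$ be a newform of level $N$, and $\Pp\mid p$ a prime such that $\overline{\rho}_{f,\Pp}$ is absolutely irreducible. Suppose that for every prime $l\le Z$ with $l\nmid N$ there is an integer $a_l\equiv c_l(f)\pmod{\Pp}$ such that
\[
|a_l|\le 2\sqrt l\qquad\text{or}\qquad a_l=\pm(l+1).
\]
Call $l$ \emph{exceptional} in the second case. Let $\nu$ be the number of positive integers up to $Z$, including $1$, all of whose prime factors are exceptional. If
\[
p>N^{1+\eps}\sqrt{M\nu},
\]
then there is a rational newform $h$, of level dividing $N$, with $c_l(h)\equiv c_l(f)\pmod{\Pp}$ for all primes $l\nmid N$.
\end{thm}

Thus for $M=1$ and a bounded number of exceptional primes, the bound is almost linear in the level. Here is a Diophantine consequence of Theorem~\ref{thm:main}.

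\begin{thm}\label{thm:Fermat}
For every $\eps>0$ there is a constant $C'(\eps)$ with the following property. Let $A,B,C$ be non-zero pairwise coprime integers, and let $R$ be the product of the odd primes dividing $ABC$. Let $p>C'(\eps)R^{3/2+\eps}$ be a prime such that $ABC$ is $p$-th power free. If
\begin{equation}\label{eqn:Fermat}
Ax^p+By^p+Cz^p=0
\end{equation}
has a solution in non-zero integers, then there are non-zero coprime integers with $a+b+c=0$ such that the product of the odd primes dividing $abc$ is $R$.

In particular, let $L$ be an odd prime that is neither a Fermat nor a Mersenne prime. Then $x^p+L^ky^p+z^p=0$ has no solution in non-zero integers with $0<k<p$ and $p>C'(\eps)L^{3/2+\eps}$.
\end{thm}

The proof of Theorem~\ref{thm:local} has two parts. The numbers $a_l$ generate a sequence of small integers $a_n$, congruent to the coefficients of $f$. In the first part we show that this sequence agrees \emph{exactly} with a cusp form of level $N$, up to a point slightly beyond the Sturm bound. For this we construct an auxiliary function on $X_0(N)$ by the box principle. In the second part we show that this cusp form is essentially a single newform. This is not a formal matter, since we know only about $N$ of its coefficients, whereas about $N^2$ are needed to test all the Hecke operators.

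We use Siegel's theorem to deal with forms having complex multiplication, so we do not claim that $C(\eps)$ is effective. The same forms are responsible for the factor involving $M$. We do not know the best possible exponent of $N$.

\section{On the History of the Problem}\label{sec:history}

The elimination of irrational newforms goes back to Serre's paper \cite{Serre}, where it is applied, following Mazur, to the equation $x^p+L^ky^p+z^p=0$. Choose a prime $l\nmid N$ with $c_l(f)\notin\Z$. If $E[p]$ arises from $f$, then $p$ divides the non-zero integer
\begin{equation}\label{eqn:norm}
l\prod_{t}\operatorname{Norm}\bigl(c_l(f)-t\bigr),
\end{equation}
where $t$ runs through $\pm(l+1)$ and the integers with $|t|\le2\sqrt l$. This is very efficient when the newforms of level $N$ can be computed.

Kraus \cite{Kraus} made the argument uniform in $N$. Let $\mu_N$ be the index of $\Gamma_0(N)$ in $\mathrm{SL}_2(\Z)$, and $g^+(N)$ the dimension of the new subspace. He showed that $f$ is rational if
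\[
p>\Bigl(1+\sqrt{\mu_N/6}\Bigr)^{2g^+(N)},
\]
and he deduced a result like Theorem~\ref{thm:Fermat} with a bound of the shape $\exp(O(R\log 2R))$. The published uniform bounds known to us are all exponential in this way. They are used, for example, by Bennett and Siksek \cite{BS} and by Das and Pratt \cite{DP}.

Our first step is in the spirit of the rationality criterion of Borel and Dwork \cite{Dwork}, which plays archimedean against $p$-adic information on a power series. Criteria of this family have been applied to modular forms by Calegari, Dimitrov and Tang \cite{CDT}. Lemma~\ref{lem:area} is a form of Gronwall's area theorem. In the second step, the count of forms without complex multiplication follows the amplification argument of Duke and Kowalski \cite{DK}.

\section{Notation and Standard Facts}

We write $F\preceq G$ if $F\le N^{o(1)}G$ as $N\to\infty$. Here, and in all implied constants, dependence is allowed only on the fixed parameters $\eps$, $\delta$, $\eta$. We often use the divisor bound: $d(n)\preceq1$ for $n\le N^{O(1)}$.

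Put $z=x+iy$ and $q=e^{2\pi iz}$. For a Laurent series $F=\sum c_n(F)q^n$ let
\[
\|F\|_Y^2=\sum_{1\le n\le Y}|c_n(F)|^2 .
\]
Let $S=S_2(\Gamma_0(N))$ and $g=\dim S$. Then $g\ll\mu_N\ll N\log\log N$. A newform $h$ satisfies $|c_n(h)|\le d(n)\sqrt n\le 2n$.

The spaces of modular forms and of cusp forms on $\Gamma_0(N)$ have bases with rational coefficients, and forms with rational coefficients have bounded denominators (see \cite[Theorem 3.52]{Shimura}). A form in $M_2(\Gamma_0(N))$ is determined by its coefficients $c_n$ with $n\le\mu_N/6$. Sturm's theorem \cite{Sturm} says that the same holds modulo a prime ideal, for forms with integral coefficients. It follows that if these first coefficients lie in $\Z$, then so do all the others.

We need two elementary counting lemmas.

\begin{lem}\label{lem:sparse}
Let $k,m$ be positive integers. At most $(2m+1)^k$ vectors in $\Z^m$ have Euclidean norm at most $\sqrt k$.
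\end{lem}
\begin{proof}
Such a vector is a sum of $k$ terms, each of which is zero or plus or minus a standard basis vector.
\end{proof}

\begin{lem}\label{lem:basis}
Let $Y\ge\mu_N/6$ be an integer. Then $S$ has a basis $\beta_1,\dots,\beta_g$ with integer coefficients such that $\prod\|\beta_i\|_Y\le(4gY^3)^{g/2}$.
\end{lem}
\begin{proof}
The first $Y$ coefficients of the integral forms make up a primitive sublattice $\Lambda\subset\Z^Y$ of rank $g$. Consider the basis of $S$ consisting of the forms $h(dz)$, with $h$ a newform. Since $\Lambda$ is primitive, the matrix expressing this basis in terms of a basis of $\Lambda$ has algebraic integer entries. Galois conjugation permutes its rows, so the square of its determinant is a non-zero rational integer. By Hadamard's inequality the covolume of $\Lambda$ is therefore at most $(4Y^3)^{g/2}$. Now apply Minkowski's second theorem.
\end{proof}

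\section{Functions with a Single Pole}

Let $\cL$ be the ring of meromorphic functions on $X_0(N)$ that are regular away from the cusp $\infty$. Let $\Omega\supset S$ be the space of weight $2$ forms $w$ such that the differential $w\,dq/q$ is meromorphic, and regular away from $\infty$. Then $\cL\,\Omega\subset\Omega$, and the residue theorem gives
\begin{equation}\label{eqn:residue}
c_0(vw)=0\qquad(v\in\cL,\ w\in\Omega).
\end{equation}

\begin{lem}\label{lem:integral}
Let $v_1,\dots,v_Y$ be integers with $\sum v_nc_n(h)=0$ for all $h\in S$. Then there is a unique $v\in\cL$ with $v=\sum v_nq^{-n}+O(q)$, and all its coefficients are integers.
\end{lem}
\begin{proof}
Existence is the Mittag-Leffler criterion \cite[\S18]{Forster}, and uniqueness is clear. By uniqueness and Galois conjugation the coefficients of $v$ are rational. They have a least common denominator $m$, since $v\Delta^{Y+1}$ is a cusp form. Suppose that a prime $l$ divides $m$. Then $mv$ reduces to a non-zero element of $q\F_l[[q]]$.

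Let $N_1$ be the radical of $N$, and put
\[
\Delta_N(z)=\prod_{d\mid N_1}\Delta(Nz/d)^{\mu(d)N_1/d}.
\]
This form has weight $12k$ for some $k>0$. By the formula for the orders of eta products \cite{Ligozat}, its order at a cusp with denominator $c\mid N$ is a positive multiple of $\sum_{d\mid N_1}\mu(d)\gcd(c,N/d)^2$. This sum vanishes unless $c=N$. Hence $\tau=E_4^{3k}/\Delta_N$ belongs to $\cL$, and $\tau=q^{-e}+\cdots\in\Z((q))$ with $e\ge1$.

The ring $\Z((q))$ is free over $\Z((1/\tau))$, with basis $1,q,\dots,q^{e-1}$. As $\infty$ is the only pole of $\tau$, the norm of $mv$ in this extension equals its norm from $\Q(X_0(N))$ to $\Q(\tau)$. The latter is a polynomial in $\tau$, and so the norm lies in $\Z[\tau]$. On the other hand, its reduction modulo $l$ is a non-zero element of $\tau^{-1}\F_l[[\tau^{-1}]]$. This is a contradiction.
\end{proof}

Any prescribed terms in negative powers of $q$ occur in some $w\in\Omega$. By adding a cusp form we can make all the periods of $w\,dq/q$ purely imaginary, and this determines $w$. We call such a $w$ \emph{normalized}. It depends $\R$-linearly on the prescribed terms. If these are real, then $w$ has real coefficients, because $\overline{w(-\bar z)}$ is also normalized.

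If $\gamma\in\Gamma_0(N)$ does not fix $\infty$, then
\begin{equation}\label{eqn:heights}
\im z\cdot\im\gamma z\le N^{-2}.
\end{equation}
So, putting $\rho=e^{-2\pi/N}$, the disc $U=\{|q|<\rho\}$ embeds in $X_0(N)$.

\begin{lem}\label{lem:area}
If $w=\sum w_nq^n\in\Omega$ is normalized, then
\[
4\pi\int_{X_0(N)\setminus U}|w|^2\,dx\,dy+\sum_{n\ge1}\frac{|w_n|^2\rho^{2n}}{n}
=\sum_{n\ge1}\frac{|w_{-n}|^2\rho^{-2n}}{n}.
\]
\end{lem}
\begin{proof}
The function $G=\operatorname{Re}\int w\,dq/q$ is single-valued and harmonic away from $\infty$, and $|\nabla G|^2=4\pi^2|w|^2$ in the coordinate $z$. Let $s<\rho$. By Green's formula, the Dirichlet integral of $G$ outside the disc $|q|<s$ is
\[
-\int_0^{2\pi}G\,\frac{\partial G}{\partial s}\,s\,d\theta
=\pi\sum_{n\ge1}\frac{|w_{-n}|^2s^{-2n}-|w_n|^2s^{2n}}{n},
\]
where $q=se^{i\theta}$. Let $s$ tend to $\rho$.
\end{proof}

\section{Lifting a Congruence}\label{sec:lift}

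The aim of this section is the following Proposition. As usual $a_{n/r}=0$ if $r\nmid n$.

\begin{prop}\label{prop:lift}
Let $0<\delta<1$ and let $N$ be sufficiently large in terms of $\delta$. Put $B=\lfloor N(\log N)^3\rfloor$, and let $r$ be the least prime not dividing $N$. Let $f$ be a newform of level dividing $N$, and $\Pp\mid p$ a prime with $\overline{\rho}_{f,\Pp}$ absolutely irreducible. Suppose that $a=\sum_{n=1}^{2B}a_nq^n\in\Z[q]$ satisfies
\begin{enumerate}
\item[(a)] $a_n\equiv c_n(f)\pmod{\Pp}$ and $|a_n|\le n^2$ for $n\le 2B$;
\item[(b)] $a_{rn}+ra_{n/r}=a_ra_n$ for $rn\le2B$;
\item[(c)] $p\ge N^\delta\|a\|_{2B}$.
\end{enumerate}
Then there is $\phi\in S$, with integer coefficients, such that $c_n(\phi)=a_n$ for $n\le B$ and $\phi\equiv f\pmod{\Pp}$.
\end{prop}

For the proof we put
\[
j=\lceil(\log\log N)^2\rceil,\qquad D=jN,\qquad H=\lfloor N^{\delta/2}\rfloor,\qquad A=\|a\|_{2B}.
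\]
Note that $N$ and $g$ are both $o(D)$, while $D\le B\preceq N$ and $\rho^{-D}\preceq1$.

\subsection{Estimates near the real axis}

For $F$ periodic and holomorphic on the upper half-plane, Parseval's identity gives
\begin{equation}\label{eqn:Parseval}
\|F\|_B^2\le e^{8\pi}\int_0^1|F(x+iy)|^2\,dx\qquad(1/B\le y\le2/B).
\end{equation}
Elements of $\cL$ and $\Omega$ can be large on these lines. We correct this by multiplying by
\[
\Theta=q^{-2D}\Delta(Nz)^{2j},
\]
which is a unit of $\Z[[q]]$.

\begin{lem}\label{lem:growth}
\begin{enumerate}
\item[(i)] On the line $y=1/B$ we have $|\Theta|\preceq1$.
\item[(ii)] If $u\in\cL$ has a pole of order at most $D$, then $|\Theta u|\preceq\max_{|q|=\rho^2}|u|$ on that line.
\item[(iii)] If $w=\sum_{n\ge-D}w_nq^n\in\Omega$ is normalized, then $\|\Theta w\|_B^2\preceq N\sum_{n=1}^D|w_{-n}|^2/n$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $y^*$ be the largest imaginary part in the $\Gamma_0(N)$-orbit of $z$. Suppose that $1/B\le y\le2/B$. Then $y^*\le B/N^2$ by \eqref{eqn:heights}. The function $(Ny)^6|\Delta(Nz)|$ is $\Gamma_0(N)$-invariant, and so is $O\bigl((1+Ny^*)^6e^{-2\pi Ny^*}\bigr)$. Hence $|\Delta(Nz)|\ll(B/N)^{12}e^{-2\pi Ny^*}$. Since $(\log N)^{O(j)}\preceq1$, we obtain
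\begin{equation}\label{eqn:Theta}
|\Theta(z)|\preceq e^{-4\pi Dy^*}.
\end{equation}
This proves (i).

Apply the maximum principle to $u$ outside the disc $|q|<\rho^2$, and to $q^Du$ inside it. We find that $|u(z)|\le e^{2\pi Dy^*}\max_{|q|=\rho^2}|u|$ for all $z$. This gives (ii).

For (iii), write $\mathcal E$ for the right-hand side in Lemma~\ref{lem:area}. Since $n+2D\ge|n|$ for $n\ge-D$, that Lemma gives
\[
\int_{X_0(N)}|w|^2e^{-8\pi Dy^*}dx\,dy\le\int_{X_0(N)\setminus U}|w|^2\,dx\,dy
+\sum_{n\ge-D}\frac{|w_n|^2\rho^{2n+4D}}{4\pi(n+2D)}\ll\mathcal E.
\]
The rectangle $0\le x<1$, $1/B\le y\le2/B$ meets each orbit in $O(B/N)$ points. Indeed, the points equivalent to $z$ give pairwise non-proportional vectors $cz+d$ of length at most $\sqrt{By}$ in the lattice $\Z Nz+\Z$, which has covolume $Ny$. By \eqref{eqn:Theta}, the integral of $|\Theta w|^2$ over the rectangle is thus $\preceq\mathcal E$. Integrating \eqref{eqn:Parseval} over $y$ gives $\|\Theta w\|_B^2\preceq B\mathcal E$, and (iii) follows.
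\end{proof}

\subsection{The auxiliary function}

\begin{lem}\label{lem:aux}
There are a non-constant $u\in\cL$, with a pole of order at most $D$, and $w\in\Omega$, such that $ua=w+O(q^{B+1})$.
\end{lem}
\begin{proof}
Call a set \emph{large} if it has at least $H^DN^{-o(D)}$ elements. Suppose that a large subset of an abelian group is divided into $N^{o(D)}$ classes. Take the biggest class, and subtract one of its members from all of them. The result is again large; we call this operation \emph{thinning}. It at most doubles any bound for a seminorm. Fix a basis $\beta_1,\dots,\beta_g$ as in Lemma~\ref{lem:basis}, with $Y=B$.

\emph{Step 1.} Start with all vectors $(u_{-1},\dots,u_{-D})\in\{1,\dots,H\}^D$. Thin according to the values of the $g$ integers $\sum_nu_{-n}c_n(\beta_i)$. There are at most $\prod(2H\sqrt D\,\|\beta_i\|_B+1)=N^{O(g)}$ classes. By Lemma~\ref{lem:integral} we obtain a large set of functions
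\[
u=\sum_{n\ge-D}u_nq^n\in\cL\cap\Z((q)),\qquad u_0=0,\qquad|u_{-n}|\le H\quad(n\ge1).
\]
Lemma~\ref{lem:area}, applied to $q\,du/dq$, shows that
\begin{equation}\label{eqn:Dirichlet}
\sum_{n\ge1}n|u_n|^2\rho^{2n}\preceq N^2H^2.
\end{equation}

\emph{Step 2.} Let $b_n=c_{-n}(ua)$. The integers $u_1,\dots,u_N$ and $b_0,\dots,b_N$ are of size $N^{O(1)}$. Thinning with $N^{O(N)}$ classes, we may suppose that they all vanish. Then \eqref{eqn:Dirichlet} and the bound for the $u_{-n}$ give
\begin{equation}\label{eqn:L2}
\sum_{n\ge-D}|u_n|^2\rho^{2n}\preceq NH^2.
\end{equation}

\emph{Step 3.} Let $P(\theta)=\sum_{n=-D}^Bu_n\rho^{2n}e^{in\theta}$. By \eqref{eqn:L2} and the Cauchy--Schwarz inequality, $P$ differs from $u(\rho^2e^{i\theta})$ by at most $N^{O(1)}\rho^B\le1$. Also by \eqref{eqn:L2}, the mean of $|P|^2$ is at most $J^2$, for some $J\preceq\sqrt NH$ independent of $u$. This mean equals the mean over $8B$ equally spaced points.

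At these points, round the real and imaginary parts of $P/(J\log^2N)$ towards zero. This gives a vector in $\Z^{16B}$ of norm at most $\sqrt N$. By Lemma~\ref{lem:sparse} there are $N^{O(N)}$ such vectors, and we thin accordingly. Now $|P|\le3J\log^2N$ at the $8B$ points. Bernstein's inequality $\max|P'|\le B\max|P|$ then shows that $|P|\le6J\log^2N$ everywhere. Thus
\begin{equation}\label{eqn:sup}
\max_{|q|=\rho^2}|u|\preceq\sqrt NH.
\end{equation}

\emph{Step 4.} Let $w_u$ be the normalized form with $w_u=\sum_{n\ge1}b_nq^{-n}+O(q)$, and put
\[
\xi_u=ua-w_u\in q\R[[q]].
\]
Both $w_u$ and $\xi_u$ are linear in $u$. By \eqref{eqn:sup} and Parseval's identity on $|q|=\rho^2$, we have $\sum_{n\ge1}|b_n|^2\preceq NH^2A^2$. Since $b_n=0$ for $0\le n\le N$, it follows that $\sum_{n\ge1}|b_n|^2/n\preceq H^2A^2$. So Lemma~\ref{lem:growth}(iii) gives $\|\Theta w_u\|_B\preceq\sqrt NHA$. The same bound holds for $\|\Theta ua\|_B$, by Lemma~\ref{lem:growth}(ii) and \eqref{eqn:Parseval}. Hypothesis (c) now gives
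\begin{equation}\label{eqn:small}
\|\Theta\xi_u/p\|_B\preceq N^{1/2-\delta/2}.
\end{equation}

\emph{Step 5.} Let $(v_1,\dots,v_B)$ be an integer vector orthogonal to $S$, and let $v$ be the function given by Lemma~\ref{lem:integral}. By \eqref{eqn:residue},
\[
\sum_{n=1}^Bv_nc_n(\xi_u)=c_0(v\xi_u)=c_0(uva).
\]
The last expression is an integer, and it involves only the $a_n$ with $n\le D+B\le2B$. It is congruent modulo $\Pp$ to $c_0(uvf)=0$, and so it is divisible by $p$. The vectors $(v_n)$ form a primitive sublattice of $\Z^B$, whose orthogonal complement is spanned by the $\beta_i$. Therefore, modulo $q^{B+1}$, the series $\xi_u/p$ is the sum of an integral series and a real linear combination of the $\beta_i$. Multiplying by $\Theta$ we can write
\[
\Theta\xi_u/p\equiv e_u+\sum_{i=1}^gt_i(u)\,\Theta\beta_i\pmod{q^{B+1}},
\qquad e_u\in\Z^B,\quad0\le t_i(u)<1.
\]

For each $i$, divide $[0,1)$ into $\lceil g\|\Theta\beta_i\|_B\rceil$ equal intervals. We have $\|\Theta\beta_i\|_B\preceq\|\beta_i\|_B$, by Lemma~\ref{lem:growth}(i) and \eqref{eqn:Parseval} applied to the truncation of $\beta_i$. So the intervals containing the $t_i(u)$ divide our functions into $N^{O(g)}$ classes. If $u',u''$ lie in the same class, then \eqref{eqn:small} gives $\|e_{u'}-e_{u''}\|_B\le\sqrt N$. By Lemma~\ref{lem:sparse}, $e_u$ takes only $N^{O(N)}$ values on a class.

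Our set is large, so there are $u'\ne u''$ with $e_{u'}=e_{u''}$. Put $u=u'-u''$. It is non-zero with constant term zero, and hence non-constant. Dividing by the unit $\Theta$, we see that $ua-w_u$ agrees with a cusp form modulo $q^{B+1}$.
\end{proof}

\subsection{Removing the poles}

\begin{lem}\label{lem:poles}
Let $r\nmid N$ be prime, and let $\phi$ be a meromorphic modular form of weight $2$ on $\Gamma_0(N)$ with $T_r\phi=\lambda\phi$. Then $\phi\in M_2(\Gamma_0(N))$.
\end{lem}
\begin{proof}
We have
\[
r\phi(rz)+\frac1r\sum_{b=0}^{r-1}\phi\Bigl(\frac{z+b}r\Bigr)=\lambda\phi(z).
\]
Suppose that $z_0$ is a pole in the upper half-plane. Regard the points $(z_0+b)/r^i$, with $i\ge0$ and $0\le b<r^i$, as the vertices of a tree, in which the children of $z$ are the points $(z+b)/r$ with $0\le b<r$. If $z$ is a child of a pole, the identity shows that $z$ or one of its children is a pole. By induction there are at least $r^k$ poles among the vertices with $i\le2k$.

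These give $r^k$ distinct sublattices $\Z(z_0+b)+\Z r^i$ of $\Lambda_0=\Z z_0+\Z$. As $\phi$ has finitely many poles modulo $\Gamma_0(N)$, each of them is of the form $\alpha\Lambda$, with $\Lambda$ in a fixed finite set. For given $\Lambda$, the $\alpha$ with $\alpha\Lambda\subset\Lambda_0$ form a group of rank at most $2$, on which the index is a positive definite integral quadratic form. Such a form represents $n$ in $O(n^{1/4})$ ways. Thus $r^k=O(r^{k/2})$, with a constant depending on $\phi$ and $r$. This is absurd for large $k$.

Now write $T_r=\pi_{2*}\pi_1^*$, where $\pi_1,\pi_2:X_0(Nr)\to X_0(N)$ are the degeneracy maps. Under either map a cusp has two preimages, with ramification indices $1$ and $r$. Every cusp of $X_0(Nr)$ ramifies under exactly one of the two maps. Let $m$ be the largest order of a pole of $\omega=\phi\,dq/q$, and suppose $m\ge2$. Then $\pi_1^*\omega$ has a pole of order $r(m-1)+1>m$ at a cusp $c$ where $\pi_2$ is unramified. At the other cusp above $\pi_2(c)$ its pole has order at most $m$. So $T_r\omega$ has a pole of order greater than $m$, a contradiction.
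\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Take $u,w$ as in Lemma~\ref{lem:aux}, and put $\phi=w/u$. Then $\phi=a+O(q^{B+1})$, and $\phi\,dq/q$ has at most $D$ poles, counted with multiplicity. The differential $(T_r\phi-a_r\phi)\,dq/q$ has at most $(r+2)D$ poles. By (b), it vanishes at $\infty$ to order at least $\lfloor B/r\rfloor$. Since $r\ll\log N$, this exceeds $(r+2)D+2g-2$. Hence $T_r\phi=a_r\phi$, and $\phi\in M_2(\Gamma_0(N))$ by Lemma~\ref{lem:poles}. By Sturm's theorem $\phi$ has integer coefficients, and $\phi\equiv f\pmod{\Pp}$.

It remains to see that $\phi$ is cuspidal. The systems of eigenvalues on the Eisenstein subspace have the form $\chi(l)+l\overline\chi(l)$. Such an eigenvalue of $T_r$ is real only if it equals $\pm(r+1)$, and then it is not a cuspidal eigenvalue. So $\phi$ is either cuspidal or Eisenstein. In the second case, the Deligne--Serre lifting lemma \cite[Lemme 6.11]{DS} shows that the eigenvalues of $f$ are congruent to an Eisenstein system. This contradicts the absolute irreducibility of $\overline{\rho}_{f,\Pp}$.
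\end{proof}

\section{Newforms with Many Eigenvalues in Common}\label{sec:RS}

In this section all newforms have level dividing $N$. We put $\lambda_h(n)=c_n(h)/\sqrt n$, which is real. We write $\sum^\flat$ for a sum over square-free $n$ coprime to $N$, and we put $W(t)=\max(1-t,0)^3$.

\begin{lem}\label{lem:RS}
Let $h,h'$ be newforms, and let $x\ge1$.
\begin{enumerate}
\item[(i)] We have
\[
\sideset{}{^\flat}\sum_n\lambda_h(n)\lambda_{h'}(n)W(n/x)=\kappa x+O\bigl(x^{3/4}N^{1/4+o(1)}\bigr),
\]
where $\kappa=0$ if $h\ne h'$, and $\kappa=N^{o(1)}$ if $h=h'$.
\item[(ii)] If neither form has complex multiplication, and they are not twists of each other, then
\[
\sideset{}{^\flat}\sum_n\lambda_h(n^2)\lambda_{h'}(n^2)W(n/x)\ll x^{3/4}N^{O(1)}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
We use the standard analytic properties of Rankin--Selberg $L$-functions, for which see \cite[Chapter 5]{IK}. The Dirichlet series in (i) is $L(s,h\times h')G(s)$, where $G$ is an Euler product. The local roots have modulus at most $1$. Hence $G$ is holomorphic with $|G|\preceq1$ for $\operatorname{Re}s\ge3/4$, and $G(1)=N^{o(1)}$ if $h=h'$. The function $L(s,h\times h')$ is entire if $h\ne h'$. If $h=h'$ it has a simple pole at $s=1$, with residue $N^{o(1)}$; the lower bound is due to Hoffstein and Lockhart \cite{HL}.

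The conductor of $h\times h'$ divides $N^2$. To see this let $l^k\,\|\,N$. If $k=1$, each local component is unramified or an unramified twist of the Steinberg representation, and the conductor exponent is $0$ or $2$. Suppose $k\ge2$. Since the central characters are trivial, the two ramification breaks of each local Weil representation are equal, and so are at most $k/2-1$. The tensor product then has conductor exponent at most $4+4(k/2-1)=2k$.

Now apply Mellin inversion and move the contour to $\operatorname{Re}s=3/4$. The convexity bound contributes $(N^2)^{1/8+o(1)}$, and the Mellin transform of $W$ is $O(|s|^{-4})$. This gives (i).

In (ii), the symmetric squares of $h$ and $h'$ are cuspidal by Gelbart and Jacquet \cite{GJ}. They are distinct by Ramakrishnan's appendix to \cite{DK}. Their convolution is therefore entire, of conductor $N^{O(1)}$, and the same argument applies.
\end{proof}

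\begin{prop}\label{prop:few}
Let $0<\eta<1$ and $V=N^{\eta/2}\sqrt M$. Let $\cH$ be a set of newforms that have the same eigenvalue at every prime $l\le V$ with $l\nmid N$. Then $\#\cH\preceq1$.
\end{prop}
\begin{proof}
We first count the forms without complex multiplication. If two of them are twists, the twisting character is quadratic and unramified outside $N$. There are $\preceq1$ such characters. So it is enough to bound the size of a subset $\cH_0$ containing no two twists.

We have $\lambda_h(l)^2-\lambda_h(l^2)=1$ for $l\nmid N$. Hence there is $e\in\{1,2\}$ such that the common value of $\lambda_h(l^e)$ has modulus at least $1/2$ for at least half of the primes $l\le V$ with $l\nmid N$. Let $k$ be a large integer depending only on $\eta$, and put $x=2V^k$. Consider the vectors $\mathbf v_h=(\lambda_h(n^e))_n$, with the inner product $\langle\mathbf v,\mathbf v'\rangle=\sum^\flat v_nv'_nW(n/x)$. Let $\mathbf y$ be their common restriction to the products of $k$ distinct primes of the above kind. Then $\langle\mathbf y,\mathbf v_h\rangle=\|\mathbf y\|^2\succeq x$. Bounding the norm of the Gram matrix by its largest row sum, we get
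\[
\#\cH_0\,\|\mathbf y\|^4=\sum_{h\in\cH_0}\langle\mathbf y,\mathbf v_h\rangle^2
\le\|\mathbf y\|^2\max_{h\in\cH_0}\sum_{h'\in\cH_0}|\langle\mathbf v_h,\mathbf v_{h'}\rangle|.
\]
By Lemma~\ref{lem:RS} and the divisor bound, the maximum is $\preceq x+x^{3/4}N^{O(1)}$. This is $\preceq x$ for $k$ large enough. Thus $\#\cH_0\preceq1$.

We now count the forms with complex multiplication by a field $K$ of discriminant $-d_K$. Here $d_K\mid N$, so there are $\preceq1$ possible fields. Such a form has no Steinberg local component, so no prime divides its level exactly once. Hence $d_K\le8M$.

Each of these forms is attached to a Hecke character $\psi$ of $K$, with $\psi((\alpha))=\alpha$ for $\alpha\equiv1\pmod N$. If $\psi,\psi'$ come from two forms in $\cH$, then $\psi'/\psi$ is a character of the ray class group $\mathcal C$ modulo $N$. Let $\gl$ lie above a prime $l\le V$ with $l\nmid N$. If $l$ is inert, then $\psi(\gl)=\psi'(\gl)=-l$. If $l$ splits, then $\psi'(\gl)$ equals $\psi(\gl)$ or $\psi(\bar\gl)$; the latter is impossible, as $\psi(\bar\gl)/\psi(\gl)$ is not a root of unity. So $\psi'/\psi$ is trivial on the subgroup $\mathcal C'$ generated by the ideals coprime to $N$ of norm at most $V$. It is therefore enough to show that $[\mathcal C:\mathcal C']\preceq1$.

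Count these ideals $\mathfrak a$ with the weight $W(\N\mathfrak a/V)$. By Siegel's theorem the main term is $VN^{o(1)}$. By the convexity bound for $\zeta_K$ the error is $\preceq V^{1/2}d_K^{1/4}\ll VN^{-\eta/4}$. So there are $\succeq V$ of them. Choose $k$, depending only on $\eta$, with $x=V^k\ge N^3$. Taking $k$-fold products and using the divisor bound, we obtain $\succeq x$ ideals of norm at most $x$ with class in $\mathcal C'$.

On the other hand, a single class contains $O\bigl(x/(N^2\sqrt{d_K})\bigr)$ ideals of norm at most $x$. Indeed, let $\gc$ be an integral ideal in the inverse class. The ideals in question give distinct points of a coset of the lattice $N\gc$, in a disc of radius $\sqrt{x\N\gc}$. This lattice has covolume $N^2\N\gc\sqrt{d_K}/2$ and minimal length at least $N\sqrt{\N\gc}$, and $x\ge N^2d_K$. It follows that $\#\mathcal C'\succeq N^2\sqrt{d_K}\succeq\#\mathcal C$.
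\end{proof}

\begin{cor}\label{cor:Gram}
Let $\cH$ be as in Proposition~\ref{prop:few}, and let $Y\ge N^{1+\eta}$. For all complex numbers $\gamma_h$,
\[
Y\sum_{h\in\cH}|\gamma_h|^2\preceq\sideset{}{^\flat}\sum_{n\le Y}\Bigl|\sum_{h\in\cH}\gamma_h\lambda_h(n)\Bigr|^2 .
\]
\end{cor}
\begin{proof}
Insert the weight $W(n/Y)$ and expand the square. By Lemma~\ref{lem:RS}(i), the diagonal entries of the resulting matrix are $YN^{o(1)}$, and the others are $\preceq YN^{-\eta/4}$ in modulus. The matrix has $\preceq1$ rows.
\end{proof}

\section{Eliminating the Exceptional Primes}\label{sec:exceptional}

We now assume the hypotheses of Theorem~\ref{thm:local}, and put
\[
\eta=\eps/4,\qquad V=N^{\eta/2}\sqrt M,\qquad Y=N^{1+\eta}\sqrt M.
\]
Thus $Z=N^\eta Y$. For $n$ composed of primes up to $Z$, define integers $a_n$ by
\[
\sum_na_nn^{-s}=\prod_{l\mid N}\bigl(1-c_l(f)l^{-s}\bigr)^{-1}
\prod_{l\le Z,\ l\nmid N}\bigl(1-a_ll^{-s}+l^{1-2s}\bigr)^{-1};
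\]
recall that $c_l(f)\in\{0,\pm1\}$ for $l\mid N$. Then $a_n\equiv c_n(f)\pmod{\Pp}$. Call a positive integer \emph{exceptional} if all its prime factors are exceptional, and let $n^*$ be the largest exceptional divisor of $n$. We have
\begin{equation}\label{eqn:size}
|a_n|\le d(n)\sqrt{nn^*}.
\end{equation}
If $m$ is exceptional, then $a_m=\pm\sigma(m)$.

\begin{lem}\label{lem:phi}
There is $\phi\in S$, with integer coefficients, such that $\phi\equiv f\pmod{\Pp}$ and $c_n(\phi)=a_n$ for all $n\le Y$.
\end{lem}
\begin{proof}
At most $Z/m$ integers $n\le Z$ have $n^*=m$. So \eqref{eqn:size} gives $\sum_{n\le Z}a_n^2\preceq\nu Z^2$.

Put $N_i=2^iN$ and $B_i=\lfloor N_i(\log N_i)^3\rfloor$. Let $k$ be least with $B_k\ge Y$. Then $2B_k\le6Y\le Z$ and $N_k\le N^2$. With $\delta=\eps/8$ we have
\[
N_k^\delta Z\sqrt\nu\le N^{1+3\eps/4}\sqrt{M\nu}<N^{-\eps/4}p.
\]
So Proposition~\ref{prop:lift} applies at each level $N_i$ with $i\le k$. It gives a cusp form $\phi_i$ of that level whose first $B_i$ coefficients are the $a_n$. Since $B_i>\mu_{N_{i+1}}/6$, we have $\phi_{i+1}=\phi_i$. Take $\phi=\phi_0$.
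\end{proof}

Let $l\le V$ be a prime with $l\nmid N$. The form $T_l\phi-a_l\phi$ has vanishing coefficients up to $Y/V>\mu_N/6$, and so it is zero. Let $\cH$ be the set of newforms of level dividing $N$ with $c_l(h)=a_l$ for all such $l$. Then $\phi$ is a linear combination of forms $h(dz)$, with $h\in\cH$ and $d\mid N$. Hence there are constants $\gamma_h$ such that
\begin{equation}\label{eqn:decomp}
c_n(\phi)=\sum_{h\in\cH}\gamma_hc_n(h)\qquad\text{whenever }\gcd(n,N)=1.
\end{equation}
Taking $n=1$ shows that some $\gamma_h$ is non-zero. In particular $\cH$ is not empty. As $2\sqrt l<l+1$, every exceptional prime exceeds $V$.

Let $\nu_0$ be the number of square-free exceptional integers up to $Y$, so that $\nu_0\le\min(\nu,Y)$. By \eqref{eqn:size} we have $\sum^\flat_{n\le Y}a_n^2/n\preceq\nu_0Y$. Corollary~\ref{cor:Gram} therefore gives $\sum|\gamma_h|^2\preceq\nu_0$. Since $\#\cH\preceq1$, we conclude that
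\begin{equation}\label{eqn:beyond}
|c_n(\phi)|\preceq\sqrt{\nu_0n}\qquad\bigl(n\le Y^2,\ \gcd(n,N)=1\bigr).
\end{equation}
This bound reaches far beyond the range in which the coefficients of $\phi$ are known.

\begin{lem}\label{lem:none}
There is no exceptional prime $l\le Y$.
\end{lem}
\begin{proof}
Let $m\le Y$ be square-free and exceptional. Then
\[
m\le\sigma(m)=|c_m(\phi)|\preceq\sqrt{\nu_0m},
\]
and so $m\le\sigma(m)\preceq\nu_0$. Suppose that $l\le Y$ is an exceptional prime. Then in particular $N^{\eta/2}<l\preceq\nu_0$.

At least half of the $\nu_0$ integers $m$ are coprime to $l$. For these, the congruence $\phi\equiv f\pmod{\Pp}$ and \eqref{eqn:beyond} give
\[
(l+1)\sigma(m)\equiv\pm c_{lm}(\phi)\pmod p,\qquad|c_{lm}(\phi)|\preceq\nu_0\sqrt l.
\]
Each $m$ has at most $4/\eta$ prime factors $l'$, and each $l'+1$ divides $\sigma(m)$. By the divisor bound, a given value of $\sigma(m)$ comes from $\preceq1$ integers $m$. So there are $\succeq\nu_0$ distinct positive integers $x\preceq\nu_0$ for which $(l+1)x$ lies within $N^{o(1)}\nu_0\sqrt l$ of a multiple of $p$.

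The number of multiples of $p$ that can occur is $\preceq1+l\nu_0/p$. Each accounts for $\preceq\nu_0/\sqrt l$ values of $x$. Hence
\[
1\preceq\frac1{\sqrt l}+\frac{\nu_0\sqrt l}{p}.
\]
The first term is at most $N^{-\eta/4}$. For the second, note that
\[
\nu_0\sqrt l\preceq\nu_0^{3/2}\le Y\sqrt\nu<N^{\eta-\eps}p.
\]
This is a contradiction for large $N$.
\end{proof}

\section{Completion of the Proofs of Theorems~\ref{thm:main} and~\ref{thm:local}}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We keep the notation of Section~\ref{sec:exceptional}. By Lemma~\ref{lem:none} we have $\nu_0=1$. Let $n\le Y^2$ be coprime to $N$ and composed of primes up to $Y$. By \eqref{eqn:size} and \eqref{eqn:beyond}, the integers $a_n$ and $c_n(\phi)$ are $\preceq Y$ in modulus. They are congruent modulo $p$, and $p>N^{\eps-\eta}Y$. So they are equal.

It follows that, for every prime $l\le Y$ with $l\nmid N$, the $n$-th coefficient of $T_l\phi-a_l\phi$ vanishes for all $n\le Y$ coprime to $N$. By \eqref{eqn:decomp}, this coefficient is
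\[
\sum_{h\in\cH}\gamma_h\bigl(c_l(h)-a_l\bigr)c_n(h).
\]
Corollary~\ref{cor:Gram} shows that $\gamma_h(c_l(h)-a_l)=0$ for all $h\in\cH$.

Fix $h$ with $\gamma_h\ne0$. Then $c_n(h)=a_n=c_n(\phi)$ for all $n\le Y$ coprime to $N$. Applying Corollary~\ref{cor:Gram} to $\phi-h$, we find that $\gamma_h=1$ and that the other constants vanish. Thus $c_n(h)=c_n(\phi)\in\Z$ for every $n$ coprime to $N$. By multiplicity one $h$ is rational, and it satisfies the required congruences.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may suppose that $\eps<1$ and $p>163$. By Mazur's theorem \cite{Mazur} the representation $E[p]$ is irreducible, and being odd it is absolutely irreducible. Let it arise from the newform $f$ of level $N$. At a prime $l\nmid Np$ it is unramified, so $E$ has good or multiplicative reduction at $l$. Accordingly $c_l(f)$ is congruent modulo $\Pp$ to an integer of modulus at most $2\sqrt l$, or to $\pm(l+1)$.

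For bounded $N$ we use \eqref{eqn:norm}: if $C(\eps)$ is large enough then $f$ is rational, and we put $h=f$. For large $N$ we apply Theorem~\ref{thm:local}, with $\eps/2$ in place of $\eps$. We have $Z<p$, and since $\nu\le Z$,
\[
N^{1+\eps/2}\sqrt{M\nu}\le N^{3/2+5\eps/8}M^{3/4}<p.
\]
In either case we obtain a rational newform $h$, of level dividing $N$, that is congruent to $f$. Let $F$ be an elliptic curve attached to $h$. Then $F[p]\cong E[p]$ by the theorems of Chebotarev and Brauer--Nesbitt.
\end{proof}

\section{The Fermat Equation with Coefficients}

Given Theorem~\ref{thm:main}, the deduction of Theorem~\ref{thm:Fermat} follows Kraus \cite{Kraus}. We give the details, to show that no exponential bound is needed along the way.

\begin{proof}[Proof of Theorem~\ref{thm:Fermat}]
We may suppose that $\gcd(x,y,z)=1$. The three terms in \eqref{eqn:Fermat} are then pairwise coprime. The Frey curve
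\[
E:\quad Y^2=X(X-Ax^p)(X+By^p)
\]
is semistable at every odd prime $l$. The valuation of its minimal discriminant there is congruent to $2v_l(ABC)$ modulo $p$. Also $p\nmid R$. By modularity \cite{Wiles,BCDT} and level-lowering \cite{Ribet}, $E[p]$ arises from a newform of level $2^kR$ with $k\le8$. Here $M=1$, so Theorem~\ref{thm:main} gives a curve $F$ of conductor dividing $2^8R$ with $F[p]\cong E[p]$. This representation is ramified at every prime dividing $R$. Hence the odd part of the conductor of $F$ is exactly $R$. Let $h$ be the newform of $F$.

Put $N'=2^{10}R$, and let $l\le\mu_{N'}/6$ be a prime with $l\nmid2R$. For $C'(\eps)$ large we have $p>(\sqrt l+1)^2\ge4\sqrt l$. So $c_l(h)\not\equiv\pm(l+1)\pmod p$, and $E$ has good reduction at $l$. Its trace of Frobenius is congruent, and hence equal, to $c_l(h)$. As $E$ has full rational $2$-torsion, we get
\begin{equation}\label{eqn:mod4}
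c_l(h)\equiv l+1\pmod4.
\end{equation}

The series $G=\sum_{n\text{ odd}}\sigma(n)q^n$ belongs to $M_2(\Gamma_0(4))$. Consider the two forms
\[
\sum_{n\text{ odd}}c_n(h)q^n\qquad\text{and}\qquad\sum_{d\mid R}\mu(d)\,d\,c_d(h)\,G(dz),
\]
both of level dividing $N'$. For $l\mid R$ we have $c_l(h)=\pm1$, and
\[
(1-T)(1-lT)\equiv\bigl(1-c_l(h)T\bigr)\bigl(1-c_l(h)lT\bigr)\pmod4.
\]
Comparing Euler factors, the two forms agree modulo $4$ up to $\mu_{N'}/6$. By two applications of Sturm's theorem they agree modulo $4$ throughout. So \eqref{eqn:mod4} holds for all $l\nmid2R$.

A theorem of Katz \cite[Theorem 2]{Katz} now shows that $F$ is isogenous to a curve whose rational torsion subgroup has order divisible by $4$. If that curve has a rational point $P$ of order $4$, then its quotient by $2P$ has full rational $2$-torsion. So in any case $F$ is isogenous to a curve
\[
Y^2=X(X-a)(X+b),
\]
where $a,b$ are integers and $\gcd(a,b)$ is square-free. An odd prime dividing $\gcd(a,b)$ would be a prime of additive reduction. Thus $\gcd(a,b)\mid2$, and the odd primes of bad reduction are those dividing $ab(a+b)$. Dividing $a$, $b$ and $c=-a-b$ by their common factor gives the required triple.

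Finally, if $R=L$ is prime, the triple gives a relation $L^m=2^n\pm1$ with $m\ge1$. It is elementary that $m=1$ or $L^m=9$, and so $L$ is a Fermat or a Mersenne prime.
\end{proof}

\end{document}
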